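\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[left=3cm,right=3cm,top=2.2cm,bottom=2.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{recol}{Recollection}
\newtheorem*{conv}{Convention}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HOM}{\underline{Hom}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
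\newcommand{\D}{\mathsf{D}}
\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\cl}{\mathrm{cl}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IQ}{\mathbb{Q}}

\title[Nagata compactification of derived and spectral spaces]{Nagata compactification\\of derived and spectral algebraic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent
We prove that every separated morphism almost of finite presentation between quasi-compact quasi-separated derived or spectral algebraic spaces has a compactification which is almost of finite presentation. For spectral algebraic spaces, and hence for derived ones in characteristic zero, we prove the same for homotopically finitely presented morphisms. As an application we construct the twisted inverse image for all separated pseudo-coherent morphisms of quasi-compact quasi-separated schemes, although these need not have pseudo-coherent compactifications.
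\end{abstract}
\maketitle

\section{Introduction}

Many constructions in algebraic geometry are carried out separately for open immersions and for proper morphisms, and are then pasted together. This rests on Nagata's theorem: a separated morphism of finite type over a quasi-compact quasi-separated base is an open immersion followed by a proper morphism. We refer to \cite{Nag63,Con07} for schemes and to \cite{CLO12} for algebraic spaces.

For example, the twisted inverse image of Grothendieck duality is defined by $f^! = j^* p^{\times}$, where $f = p \circ j$ is a compactification and $p^{\times}$ is right adjoint to $p_*$ \cite{Del66,Lip09}. The proof that this is well-defined uses Kiehl's finiteness theorem \cite{Kie72}, which requires $p$ to be pseudo-coherent. This condition is automatic for noetherian schemes, but not for general ones. Its counterpart in derived and spectral algebraic geometry is that $p$ is \emph{almost of finite presentation}, and this is a restriction even over a field. There is also the stronger condition of being \emph{homotopically finitely presented}, which says that the cotangent complex is moreover perfect.

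This leads to the question whether Nagata's theorem holds in derived and spectral algebraic geometry with these finiteness conditions. For derived schemes almost of finite type over a field of characteristic zero, compactifications appear in the work of Gaitsgory and Rozenblyum \cite[Chapter 5, \S 2]{GR17}; see also \cite[Lecture VIII]{Sch22} for the noetherian setting. There, being almost of finite presentation can be checked on each homotopy sheaf of the structure sheaf separately. This fails over a general base, and homotopical finite presentation has no such description even over a field. We know of no earlier compactification theorem in either of these two situations. The lack of a derived Nagata theorem is named in \cite{GD26} as the obstacle to the usual construction of $f^!$.

We answer the question with the following two theorems.

\begin{thm}\label{intro-afp}
Let $f : X \to S$ be a separated morphism almost of finite presentation between quasi-compact quasi-separated derived or spectral algebraic spaces. Then $f$ factors as
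\[X \xrightarrow{\;j\;} Y \xrightarrow{\;p\;} S,\]
where $j$ is an affine open immersion and $p$ is proper and almost of finite presentation. One can arrange that a given perfect complex on $X$ extends to a perfect complex on $Y$, and that $Y$ is a scheme if $X$ and $S$ are schemes.
\end{thm}

\begin{thm}\label{intro-hfp}
In Theorem \ref{intro-afp}, assume that the spaces are spectral, or derived over $\IQ$. If $f$ is homotopically finitely presented, then $p$ can be chosen homotopically finitely presented.
\end{thm}

Thus, a separated derived scheme of finite type over $\mathbb{C}$ with perfect cotangent complex is open in a proper one with perfect cotangent complex. In contrast, Kontsevich's conjecture that homotopically finitely presented dg categories have smooth categorical compactifications was disproved by Efimov \cite{Efi20}. We do not prove Theorem \ref{intro-hfp} for simplicial commutative rings in positive or mixed characteristic, see Remark \ref{limits}.

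Both theorems are obtained by putting a derived structure on a classical compactification of the underlying classical space $X^{\cl}$. Properness plays no role in this step, and we can say exactly when it is possible.

\begin{thm}\label{intro-lift}
Let $X \to S$ be a morphism almost of finite presentation between quasi-compact quasi-separated derived or spectral algebraic spaces. Let $X^{\cl} \to Y_0$ be an affine open immersion into a classical algebraic space of finite presentation over $S^{\cl}$.
\begin{enumerate}
\item It is the truncation of an open immersion $X \to Y$ over $S$, where $Y$ is almost of finite presentation over $S$.
\item In the spectral case, $Y$ can be chosen homotopically finitely presented if and only if $L_{X/S}|_{X^{\cl}}$ is the restriction of a perfect complex on $Y_0$.
\end{enumerate}
\end{thm}

The condition in (2) can fail for a homotopically finitely presented $X$ (Example \ref{cone}), but we will see that it holds for a suitable compactification. Since the homotopy sheaves of $\O_Y$ need not be of finite type, we do not try to extend those of $\O_X$ one at a time. We extend the cotangent complex instead, and we realize the error term as a square-zero extension. This is repeated infinitely often. In order to end up with a perfect cotangent complex, we need the following form of the approximation theorem of Lipman and Neeman \cite{LN07}. What matters is that $a$ does not depend on $n$.

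\begin{prop}\label{intro-approx}
Let $Y$ be a quasi-compact quasi-separated derived or spectral algebraic space, and let $Z \subseteq Y$ be closed with quasi-compact complement. There is an integer $a \geq 0$ with the following property. For every almost perfect complex $F$ supported on $Z$ and every $n \in \IZ$ there is a morphism $P \to F$ with $n$-connective cofiber, where $P$ is perfect, supported on $Z$ and of Tor-amplitude $\leq n+a$.
\end{prop}

Theorem \ref{intro-afp} is of interest even for ordinary schemes, because a separated pseudo-coherent morphism need not have a classical pseudo-coherent compactification (Example \ref{noclassical}). Without noetherian hypotheses, Nayak has constructed the pseudofunctor $f \mapsto f^!$ for composites of \'etale morphisms and proper flat pseudo-coherent morphisms \cite[Theorem 7.3.2]{Nay05}; see also the account in \cite{Lip19}, and see \cite{Jia23} for an approach without compactifications. We obtain the general case. Here $\D^+(X)$ denotes the category of quasi-coherent complexes $F$ with $H^i(F)=0$ for $i \ll 0$.

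\begin{thm}\label{intro-dual}
On the $\infty$-category of quasi-compact quasi-separated spectral algebraic spaces and separated morphisms almost of finite presentation there is a contravariant functor
\[X \mapsto \D^+(X), \quad f \mapsto f^!\]
such that $f^!$ is right adjoint to $f_*$ for proper $f$, equals $f^*$ for \'etale $f$, and commutes with flat base change. In particular, such a pseudofunctor exists for all separated pseudo-coherent morphisms of quasi-compact quasi-separated schemes.
\end{thm}

Section \ref{sec:finite} fixes the finiteness conditions. In Section \ref{sec:approx} we deduce Proposition \ref{intro-approx} from Deligne's formula, and in Section \ref{sec:extend} we extend complexes from open subspaces. Section \ref{sec:square} contains the required deformation theory. Theorems \ref{intro-afp}, \ref{intro-hfp} and \ref{intro-lift} are proven in Sections \ref{sec:afp} and \ref{sec:hfp}, and Theorem \ref{intro-dual} in Section \ref{sec:dual}.

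\tableofcontents

\section{Finiteness conditions}
\label{sec:finite}

\begin{conv}
We treat two cases simultaneously. A \emph{ring} is a connective $\mathbb{E}_\infty$-ring in the \emph{spectral case} and a simplicial commutative ring in the \emph{derived case}. The two theories agree over $\IQ$. A \emph{space} is a quasi-compact quasi-separated algebraic space modelled on such rings. Being a scheme, and being an affine, separated or proper morphism, are tested on classical truncations.

We write $\D(Y)$ for the stable $\infty$-category of quasi-coherent complexes on $Y$, and $\Hom$ for homotopy classes of morphisms. The grading is homological, and $F$ is \emph{$n$-connective} if $\pi_i F = 0$ for $i<n$. A complex is \emph{supported on} a closed subset if it vanishes on the complement.
\end{conv}

\begin{recol}
Perfect complexes on a space $Y$ are compact in $\D(Y)$. There is an integer $c(Y) \geq 0$ such that $\Gamma(Y,-)$ lowers connectivity by at most $c(Y)$. Hence, if $P$ is perfect of Tor-amplitude $\leq a$ and $F$ is $n$-connective, then
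\begin{equation}\label{vanish}
\Hom(P,F) = 0 \quad \text{for } n > a + c(Y).
\end{equation}
Pushforward along a morphism of spaces preserves colimits and satisfies base change and the projection formula. For all this see \cite[\S\S 2.5, 3.4]{Lur18}.
\end{recol}

\begin{recol}
A complex $F$ is \emph{perfect to order $n$} if \'etale locally it receives a morphism from a perfect complex with $(n+1)$-connective cofiber. It is \emph{almost perfect} if this holds for all $n$. We will use the following facts from \cite[\S 2.7]{Lur18} and \cite[\S 7.2.4]{Lur17}.
\begin{enumerate}
\item[(P1)] Complexes which are perfect to order $n$ are closed under extensions and cofibers, and they include the $(n+1)$-connective ones. If $F$ is perfect to order $n$ and $G$ is perfect to order $n+1$, then the fiber of any morphism $F \to G$ is perfect to order $n$.
\item[(P2)] If $F$ is $n$-connective and perfect to order $n$, then $\pi_n F$ is of finite type.
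\item[(P3)] Let $i : Y \to Y'$ be an isomorphism on classical truncations, and let $F \in \D(Y')$ be connective. If $i^* F$ is $n$-connective, perfect to order $n$, or perfect, then so is $F$.
\item[(P4)] An almost perfect complex of finite Tor-amplitude is perfect.
\end{enumerate}
\end{recol}

\begin{recol}
We need three facts about the cotangent complex of a homomorphism of rings $A \to B$. See \cite[\S 7.4.3]{Lur17} for the spectral case, and \cite[\S 3.2]{Lur04} and \cite[\S 25.3.6]{Lur18} for the derived case.
\begin{enumerate}
\item[(L1)] $B$ is almost of finite presentation (resp.\ homotopically finitely presented) over $A$ if and only if $\pi_0 B$ is a finitely presented $\pi_0 A$-algebra and $L_{B/A}$ is almost perfect (resp.\ perfect).
\item[(L2)] Assume that $\fib(A \to B)$ is $m$-connective, where $m \geq 1$. Then $L_{B/A}$ is $(m+1)$-connective. The fiber of the canonical morphism
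\[\varepsilon : B \otimes_A \cofib(A \to B) \to L_{B/A}\]
is $(2m+2)$-connective in the spectral case and $(m+3)$-connective in the derived case.
\item[(L3)] If $\pi_0 A \to \pi_0 B$ is bijective and $L_{B/A}=0$, then $A \to B$ is an equivalence.
\end{enumerate}
\end{recol}

\begin{defi}
Let $P \to F$ be a morphism of complexes with cofiber $Q$, and let $G \to Q$ be another morphism. We say that $P' \coloneqq F \times_Q G$ arises from $P$ by \emph{attaching} $G$.
\end{defi}

Thus, there is a cofiber sequence $P \to P' \to G$, and $\cofib(P' \to F) \simeq \cofib(G \to Q)$. The latter is $(k+1)$-connective when $G$ and $Q$ are $k$-connective and $\pi_k G \to \pi_k Q$ is surjective.

\section{Approximation by perfect complexes}
\label{sec:approx}

In this section we follow the method of Thomason--Trobaugh \cite[\S 5]{TT90}, Bondal--Van den Bergh \cite{BB03} and Lipman--Neeman \cite{LN07}, keeping track of Tor-amplitudes.

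Let $V = \Spec(A)$, let $f=(f_1,\dotsc,f_s)$ be elements of $\pi_0 A$, and let $w : W \to V$ be the inclusion of $\bigcup_i D(f_i)$. We define
\[K_k(f) \coloneqq \bigotimes_{i=1}^{s} \cofib(f_i^k : \O_V \to \O_V), \qquad I_k(f) \coloneqq \fib\bigl(\O_V \to K_k(f)\bigr).\]
These complexes are perfect of Tor-amplitude in $[0,s]$, they form inverse systems in $k$, and $I_k(f) \to \O_V$ is an equivalence on $W$. The next lemma is Deligne's formula \cite{Del66}, with the $I_k(f)$ in place of the powers of an ideal. Compare \cite[5.4]{TT90}, and \cite[Proposition 4.1]{Bra20} for a non-noetherian version for modules which also uses non-injective morphisms to the structure sheaf.

\begin{lemma}\label{deligne}
For every perfect complex $P$ on $V$ and every $F \in \D(V)$, restriction induces an isomorphism
\[{\varinjlim}_k \Hom(I_k(f) \otimes P,F) \cong \Hom(P|_W,F|_W).\]
In particular, a morphism $P \to F$ which is zero on $W$ extends to $K_k(f) \otimes P$ for some $k$.
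\end{lemma}

\begin{proof}
The colimit of the duals $K_k(f)^{\vee}$ is $\bigotimes_i \fib(\O_V \to \O_V[f_i^{-1}])$, which is the fiber of $\O_V \to w_* \O_W$. Hence, ${\varinjlim}_k I_k(f)^{\vee} \otimes F \simeq w_* w^* F$ by the projection formula. Now apply $\Hom(P,-)$ and use that $P$ is compact.
\end{proof}

\begin{lemma}\label{double}
Let $Z \subseteq V$ be the vanishing locus of $g=(g_1,\dotsc,g_t)$. For every $a \geq 0$ there is some $b \geq a+1$ with the following property. Let $E$ be a perfect complex on $W$, supported on $Z$ and of Tor-amplitude in $[0,a]$, let $F \in \D(V)$, and let $u : E \to F|_W$ be a morphism. Then
\[(u,0) : E \oplus E[1] \to F|_W\]
is the restriction of a morphism $P \to F$, where $P$ is perfect, supported on $Z$ and of Tor-amplitude in $[0,b]$.
\end{lemma}

\begin{proof}
The complex $w_* E$ is supported on $Z$. Starting with $P_0=0$, we construct perfect complexes $P_k \to w_* E$ supported on $Z$ whose cofibers $Q_k$ are $k$-connective on $W$. Given $P_k$, the sheaf $\pi_k Q_k|_W$ is of finite type by (P2), so it is generated by finitely many morphisms $\O_V[k] \to Q_k$. By Lemma \ref{deligne}, applied to $g$, each of them extends to some $K_l(g)[k]$. We obtain $P_{k+1}$ by attaching these complexes.

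Let $N \coloneqq a + c(W) + 1$. Then $P_N$ has Tor-amplitude in $[0,N+t]$, and $\Hom(E,Q_N|_W)=0$ by \eqref{vanish}. Hence, $E$ is a direct summand of $P_N|_W$. Let $e$ be the corresponding projector. By Lemma \ref{deligne}, $1-e$ extends to a morphism $v : I_k(f) \otimes P_N \to P_N$ for some $k$. We have $\cofib(v)|_W \simeq E \oplus E[1]$. Again by Lemma \ref{deligne}, $(u,0)$ extends to $P \coloneqq I_l(f) \otimes \cofib(v)$ for some $l$. Thus, $b \coloneqq N+t+2s+1$ works.
\end{proof}

\begin{prop}\label{generate}
Let $Y$ be a space and let $Z \subseteq Y$ be closed with quasi-compact complement. There is some $a \geq 0$ such that for every connective complex $F$ supported on $Z$, the sheaf $\pi_0 F$ is generated by the images of morphisms $P \to F$, where $P$ is perfect, supported on $Z$ and of Tor-amplitude in $[0,a]$.
\end{prop}

\begin{proof}
We use induction on the length of a scallop decomposition \cite[Theorem 3.4.2.1]{Lur18}, the case $Y = \emptyset$ being trivial. So we may assume that the claim holds, with a constant $a'$, on a quasi-compact open subspace $U \subseteq Y$, and that there is an \'etale morphism $V \to Y$ with $V$ affine which is an isomorphism over $Y \setminus U$. Let $W \coloneqq U \times_Y V$. By Nisnevich excision,
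\begin{equation}\label{glue}
\D(Y) \simeq \D(U) \times_{\D(W)} \D(V).
\end{equation}
Choose $f=(f_1,\dotsc,f_s)$ and $g=(g_1,\dotsc,g_t)$ which cut out $V \setminus W$ and the preimage of $Z$. Let $b$ be the constant which Lemma \ref{double} associates to $a'$. Let $\mathcal{P}$ be the class of perfect complexes on $Y$ which are supported on $Z$ and of Tor-amplitude in $[0,b]$.

Let $H \in \D(Y)$ be supported on $Z$ and let $k \in \IZ$. We apply the induction hypothesis to $(\tau_{\geq k} H|_U)[-k]$ and extend the resulting morphisms by means of Lemma \ref{double} and \eqref{glue}. This gives a morphism from a direct sum of objects of $\mathcal{P}[k]$ to $H$ which is surjective on $\pi_k$ over $U$. By attaching such direct sums successively for $k=0,\dotsc,c(W)$, we find a cofiber sequence
\[G \to F \to F'\]
of connective complexes supported on $Z$ such that $F'|_U$ is $(c(W)+1)$-connective. The image of $\pi_0 G \to \pi_0 F$ is generated by the images of objects of $\mathcal{P}$. It remains to deal with $\pi_0 F'$.

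By \eqref{vanish}, every morphism $\O_V \to F'|_V$ is zero on $W$. It is also zero outside of $Z$. Applying Lemma \ref{deligne} twice, we extend it to some $K \coloneqq K_k(f) \otimes K_l(g)$. Since $K|_W=0$, we may regard $K \to F'$ as a morphism on $Y$ by \eqref{glue}. The images of these morphisms generate $\pi_0 F'$.

We claim that $K[-1] \to F'[-1] \to G$ factors through an iterated extension $G_0$ of \emph{finite} direct sums of objects of $\mathcal{P}[k]$, $0 \leq k \leq c(W)$. In fact, this holds for every morphism $C \to G$ with $C$ compact, by the following standard induction. Let $G' \to G \to G''$ be the last attachment. Then $C \to G''$ factors through a finite subsum $G''_0$. Let $C' \coloneqq \fib(C \to G''_0)$. By induction $C' \to G'$ factors through some $G'_0$, and we take $G_0 \coloneqq C \sqcup_{C'} G'_0$.

Now let $P \coloneqq \cofib(K[-1] \to G_0)$. There is a morphism $P \to F$ lying over $K \to F'$, and $\pi_0 P \to \pi_0 K$ is surjective since $G_0$ is connective. Hence, $a \coloneqq \max(b+c(W),s+t)$ works.
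\end{proof}

\begin{proof}[Proof of Proposition \ref{intro-approx}]
Take $a$ from Proposition \ref{generate}. For $n \ll 0$ we can use $P=0$. Suppose that $P \to F$ has been constructed for $n$, with cofiber $Q$. Then $\pi_n Q$ is of finite type by (P2). Hence, there is a morphism $G[n] \to Q$ which is surjective on $\pi_n$, where $G$ is perfect, supported on $Z$ and of Tor-amplitude in $[0,a]$. Attaching $G[n]$ proves the claim for $n+1$.
\end{proof}

\section{Extension of complexes}
\label{sec:extend}

The following result replaces the extension of coherent sheaves from an open subscheme of a noetherian scheme.

\begin{prop}\label{extend}
Let $j : U \to Y$ be an affine open immersion of spaces and let $n \in \IZ$. Let $L \in \D(Y)$ be perfect to order $n-1$. Let $M \to j^* L$ be a morphism with $n$-connective cofiber, where $M$ is almost perfect. Then it is the restriction of a morphism $\overline{M} \to L$ with $n$-connective cofiber, where $\overline{M}$ is almost perfect.
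\end{prop}

\begin{proof}
Let $N \coloneqq \cofib(M \to j^* L)$ and $K \coloneqq \fib(L \to j_* N)$, so that $j^* K \simeq M$. Since $j$ is affine, $j_* N$ is $n$-connective. We construct a sequence of perfect complexes $P_k \to K$ such that
\[Q'_k \coloneqq \cofib(P_k \to K) \quad \text{and} \quad Q_k \coloneqq \cofib(P_k \to L)\]
have the following properties: $j^* Q'_k$ is $k$-connective, and $Q_k$ is $\min(k,n)$-connective. For $k \ll 0$ we take $P_k=0$.

Suppose that $P_k$ is given. By (P1) and (P2), $\pi_k j^* Q'_k$ is of finite type. If $k<n$, then also $\pi_k Q_k$ is of finite type, and the cofiber sequence $Q'_k \to Q_k \to j_* N$ shows that $\pi_k Q'_k \to \pi_k Q_k$ is surjective. We apply Proposition \ref{generate} with $Z=Y$ to $(\tau_{\geq k} Q'_k)[-k]$. It provides a connective perfect complex $G$ and a morphism $G[k] \to Q'_k$ such that $\pi_0 j^* G$ surjects onto $\pi_k j^* Q'_k$ and, in case $k<n$, $\pi_0 G$ surjects onto $\pi_k Q_k$. Attaching $G[k]$ yields $P_{k+1}$.

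Let $\overline{M} \coloneqq {\varinjlim}_k P_k$. The cofiber of $P_k \to \overline{M}$ is $k$-connective, so that $\overline{M}$ is almost perfect. Since ${\varinjlim}_k\, j^* Q'_k = 0$, we have $j^* \overline{M} \simeq M$. Finally, $\cofib(\overline{M} \to L) \simeq {\varinjlim}_k Q_k$ is $n$-connective.
\end{proof}

Perfect complexes do not extend in general, but they do after a blow-up. This is an application of flattening by Fitting ideals \cite[I, 5.4]{RG71}, in the spirit of \cite{KST18}.

\begin{prop}\label{classical}
Let $X \to S$ be a separated morphism of finite presentation between classical spaces, and let $E$ be a perfect complex on $X$. There is an affine open immersion $X \to Y$ over $S$ into a classical space which is proper and of finite presentation over $S$, such that $E$ extends to a perfect complex on $Y$. If $X$ and $S$ are schemes, then $Y$ can be taken to be a scheme.
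\end{prop}

\begin{proof}
The conclusion is stable under classical base change. By noetherian approximation (see \cite{CLO12} and \cite[3.20, Appendix C]{TT90}) we may therefore assume that $S$ is of finite type over $\IZ$. We treat the connected components of $X$ separately, so that $E$ has constant Euler characteristic $\chi$. Choose a compactification $Y$ by \cite[Theorem 1.2.1]{CLO12}, resp.\ \cite{Con07} for schemes. After a blow-up, $X$ is the complement of an effective Cartier divisor. Then $X \to Y$ is affine and schematically dense. By Proposition \ref{extend} with $L=0$ and $n \ll 0$, the complex $E$ extends to an almost perfect complex $F$ on $Y$.

Choose $m$ such that $E$ has Tor-amplitude $\leq m-1$. \'Etale locally, $F$ is represented by a complex $F_\bullet$ of finite free modules with $F_i=0$ for $i \ll 0$. The module $Q \coloneqq \coker(F_{m+1} \to F_m)$ is locally free over $X$, of rank
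\[r \coloneqq (-1)^m \Bigl(\chi - \sum_{i<m} (-1)^i \rk F_i\Bigr).\]
The Fitting ideal $\Fit_r(Q)$ does not depend on $F_\bullet$. Indeed, over a local ring $F_\bullet$ is the direct sum of the minimal complex and of shifts of $\O \xrightarrow{1} \O$. Such a summand either changes neither $Q$ nor $r$, or it adds a copy of $\O$ to $Q$ and increases $r$ by one. Hence, these ideals glue to a coherent ideal on $Y$, which is the unit ideal on $X$. Let $b : Y' \to Y$ be its blow-up. Then $X \to Y'$ is still affine and schematically dense.

Since $X$ is schematically dense in $Y$, we have $\Fit_{r-1}(Q)=0$. By \cite[I, 5.4]{RG71}, the quotient $Q'$ of the underived pullback $b^* Q$ by the sections which vanish on $X$ is locally free. The homomorphism $b^* Q \to b^* F_{m-1}$ is injective on $X$, and its target has no non-zero sections which vanish on $X$. Its image is therefore $Q'$. It follows that $\tau_{\leq m-1}(b^* F)$ is locally represented by
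\[0 \to Q' \to b^* F_{m-1} \to b^* F_{m-2} \to \cdots.\]
Thus, $\tau_{\leq m-1}(b^* F)$ is a perfect complex on $Y'$, and it restricts to $E$.
\end{proof}

\section{Square-zero extensions}
\label{sec:square}

\begin{recol}
Let $Y \to S$ be a morphism of spaces, let $C \in \D(Y)$ be $2$-connective, and let $\eta : L_{Y/S} \to C$ be a morphism. It defines a \emph{square-zero extension} $i : Y \to Y^{\eta}$ over $S$, with a cofiber sequence
\[\O_{Y^\eta} \to i_* \O_Y \to i_* C.\]
See \cite[\S 7.4.1]{Lur17} and \cite[\S\S 17.1.3, 25.3]{Lur18}. The morphism $i$ is an isomorphism on classical truncations, and it is an equivalence over every open subspace on which $C$ vanishes.

Let $T$ be either a space over $S$ or the product $S \times \Perf$, where $\Perf$ is the stack of perfect complexes. Then $T$ is nilcomplete and infinitesimally cohesive, and it has a cotangent complex $L_{T/S}$, which is perfect in the second case; see \cite[Chapter 17, \S 19.2]{Lur18} and \cite{TV07}. Consequently, extensions of an $S$-morphism $t : Y \to T$ to $Y^\eta$ correspond, naturally in $T$, to factorizations of $\eta$ through
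\[L_{Y/T} = \cofib(t^* L_{T/S} \to L_{Y/S}).\]
\end{recol}

\begin{rem}\label{mult}
Let $A \to B$ be a homomorphism of rings with $m$-connective fiber, and let $D$ be an $n$-connective $B$-module. The multiplication $B \otimes_A D \to D$ has an $A$-linear section with cofiber $\cofib(A \to B) \otimes_A D$. Hence, its fiber is $(n+m+1)$-connective.
\end{rem}

The next lemma says that $Y^\eta$ realizes $\fib(\eta)$ as a cotangent complex, up to an error which is more connective than $C$.

\begin{lemma}\label{error}
Assume that $C$ is $n$-connective, where $n \geq 2$. Then $i^* L_{Y^\eta/S} \to L_{Y/S}$ lifts to a morphism
\[i^* L_{Y^\eta/S} \to \fib(\eta)\]
whose cofiber is $(n+2)$-connective. In the spectral case the cofiber is even $2n$-connective.
\end{lemma}

\begin{proof}
The identity of $Y^\eta$ extends $i$. It therefore gives a factorization of $\eta$ through a morphism $\theta : L_{Y/Y^\eta} \to C$, and hence a cofiber sequence
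\[i^* L_{Y^\eta/S} \to \fib(\eta) \to \fib(\theta).\]
Locally, write $i$ as $\Spec(B) \to \Spec(A)$. The morphism $\varepsilon : B \otimes_A C \to L_{B/A}$ of (L2) is induced by the universal derivation, so that $\theta \circ \varepsilon$ is the multiplication. By Remark \ref{mult}, $\fib(\theta \circ \varepsilon)$ is $2n$-connective. Now the claim follows from (L2) with $m=n-1$, the inequality $2n \geq n+2$ and the cofiber sequence $\fib(\varepsilon) \to \fib(\theta \circ \varepsilon) \to \fib(\theta)$.
\end{proof}

\begin{rem}\label{tower}
Let $Y_k \to Y_{k+1}$ be a sequence of square-zero extensions over $S$ by morphisms with $n_k$-connective targets, where $n_k \geq 2$ is non-decreasing and unbounded. All $Y_k$ have the same \'etale site, and each homotopy sheaf of $\O_{Y_k}$ is eventually constant. Hence, ${\varprojlim}_k \O_{Y_k}$ is the structure sheaf of a space $Y_\infty$ with the same classical truncation. The fiber of $\O_{Y_\infty} \to \O_{Y_k}$ is $(n_k-1)$-connective, so that $L_{Y_k/Y_\infty}$ is $n_k$-connective by (L2). If $T$ is nilcomplete, a morphism $Y_\infty \to T$ is the same as a compatible family of morphisms $Y_k \to T$.
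\end{rem}

\section{Compactifications almost of finite presentation}
\label{sec:afp}

We now prove Theorem \ref{intro-lift}(1). It is the case $E=0$, $E_0=0$ of the following statement.

\begin{thm}\label{lift}
Let $X \to S$ be a morphism of spaces which is almost of finite presentation. Let $X^{\cl} \to Y_0$ be an affine open immersion into a classical space of finite presentation over $S^{\cl}$. Let $E$ and $E_0$ be perfect complexes on $X$ and $Y_0$ with $E|_{X^{\cl}} \simeq E_0|_{X^{\cl}}$. Then $X^{\cl} \to Y_0$ is the truncation of an open immersion $X \to Y$ over $S$ such that $Y$ is almost of finite presentation over $S$ and $E$ extends to a perfect complex on $Y$.
\end{thm}

\begin{proof}
Let $T \coloneqq S \times \Perf$. The two complexes define morphisms $X \to T \leftarrow Y_0$ which agree on $X^{\cl}$. We will construct square-zero extensions $Y_2 \to Y_3 \to \cdots$ over $T$ with classical truncation $Y_0$. Denoting by $U_n \subseteq Y_n$ the open subspace which corresponds to $X^{\cl}$, we will also construct compatible morphisms $\varphi_n : U_n \to X$ over $T$. They will have the following properties:
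\begin{enumerate}
\item[(a)] $L_{Y_n/S}$ is perfect to order $n-1$.
\item[(b)] $L_{U_n/X}$ is $n$-connective.
\end{enumerate}

Let $Y_2 \coloneqq Y_0$, and let $\varphi_2$ be the inclusion $X^{\cl} \to X$. Then (b) holds by (L2). For (a), write $Y_0 \to S$ locally as $\Spec(B) \to \Spec(A)$. A finite presentation of $B$ over $\pi_0 A$ defines a homotopically finitely presented $A$-algebra $A'$ with $\pi_0 A' = B$. Then $B \otimes_{A'} L_{A'/A}$ is perfect, and the cofiber $L_{B/A'}$ of its morphism to $L_{B/A}$ is $2$-connective by (L2).

Suppose that $Y_n$ and $\varphi_n$ are given. Since $L_{T/S}$ is perfect, $L_{Y_n/T}$ is perfect to order $n-1$, and $L_{X/T}$ is almost perfect. The open immersion $U_n \to Y_n$ is affine. By (b) and Proposition \ref{extend}, the cofiber sequence
\[\varphi_n^* L_{X/T} \to L_{U_n/T} \to L_{U_n/X}\]
is the restriction of a cofiber sequence
\[M \to L_{Y_n/T} \to C\]
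in which $M$ is almost perfect and $C$ is $n$-connective. Let $\eta$ be the composition $L_{Y_n/S} \to L_{Y_n/T} \to C$, and define $Y_{n+1} \coloneqq Y_n^{\eta}$. Since $\eta$ factors through $L_{Y_n/T}$, the morphism $Y_n \to T$ extends to $Y_{n+1}$. On $U_n$ this factorization is induced by the one through $L_{U_n/X} \simeq C|_{U_n}$. Hence, $\varphi_n$ extends to a morphism $\varphi_{n+1} : U_{n+1} \to X$ over $T$.

The complex $\fib(\eta)$ is an extension of $M$ and the pullback of $L_{T/S}$, so it is almost perfect. By Lemma \ref{error}, $L_{Y_{n+1}/S}|_{Y_n}$ is the fiber of a morphism from $\fib(\eta)$ to an $(n+2)$-connective complex. Thus, (P1) and (P3) imply (a) for $n+1$. As a space over $X$, $U_{n+1}$ is the square-zero extension of $U_n$ defined by the identity of $L_{U_n/X}$. By Lemma \ref{error}, now with base $X$, the cofiber of $L_{U_{n+1}/X}|_{U_n} \to 0$ is $(n+2)$-connective. Together with (P3) this implies (b) for $n+1$.

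Let $Y \coloneqq Y_\infty$ as in Remark \ref{tower}, and let $U \subseteq Y$ be the open subspace corresponding to $X^{\cl}$. We obtain a morphism $Y \to T$ and a morphism $\varphi : U \to X$ over $T$. Since $L_{Y_n/Y}$ is $n$-connective, (a), (P1) and (P3) show that $L_{Y/S}$ is perfect to order $n-2$ for all $n$. By (L1), $Y$ is almost of finite presentation over $S$. In the same way, (b) shows that $L_{U/X}$ is $(n-1)$-connective for all $n$, hence zero. By (L3), $\varphi$ is an equivalence. Finally, the perfect complex classified by $Y \to T$ restricts to $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-afp}]
Let $E$ be a perfect complex on $X$. Apply Proposition \ref{classical} to $X^{\cl} \to S^{\cl}$ and $E|_{X^{\cl}}$, and then apply Theorem \ref{lift}. The remaining assertions only depend on classical truncations.
\end{proof}

Even when $X$ and $S$ are classical, $Y$ cannot always be chosen classical. Recall that a morphism of classical spaces is \emph{pseudo-coherent} if it is locally given by $A \to B$, where $B$ is a quotient of some $A[x_1,\dotsc,x_n]$ and almost perfect as a module over it. This is equivalent to being almost of finite presentation \cite[\S 5.2.2]{Lur18}.

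\begin{ex}\label{noclassical}
Let $k$ be a field, let $R_0 \coloneqq k[[s,t]]$, and let $R \coloneqq R_0 \oplus I$ be the trivial square-zero extension by the $R_0$-module $I \coloneqq k^{(\IN)}$. Since $R[t^{-1}] = R_0[t^{-1}]$, the morphism
\[X \coloneqq \Spec\bigl(R[t^{-1}]/(s)\bigr) \to S \coloneqq \Spec(R)\]
is a regular immersion, and in particular separated and pseudo-coherent. We claim that $X$ is not open in any classical space $Y$ which is proper and pseudo-coherent over $S$.

Let $\Spec(B)$ be an \'etale chart of such a space $Y$, and write $B$ as a quotient of $R[x_1,\dotsc,x_n]$. Then
\[\Tor_2^R(B,R_0) \cong \Tor_1^R(B,I) \cong \Tor_1^R(B,k)^{(\IN)}\]
is finitely generated over the noetherian ring $R_0[x_1,\dotsc,x_n]$. Hence, $\Tor_1^R(B,k)$ vanishes, and so does its quotient $\Tor_1^{R_0}(B/IB,k)$. By the local criterion for flatness, the classical base change of $Y$ to $R_0$ is flat along the closed fiber. Since it is proper and the flat locus is open, it is flat everywhere. It therefore cannot contain $X$, which is not flat over $R_0$.
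\end{ex}

\section{Homotopically finitely presented compactifications}
\label{sec:hfp}

\begin{conv}
From now on we work in the spectral case.
\end{conv}

\begin{thm}\label{perfectify}
Let $Y \to S$ be a morphism of spaces which is almost of finite presentation, and let $X \subseteq Y$ be a quasi-compact open subspace. Assume that $L_{X/S}$ is the restriction of a perfect complex on $Y$. Then there is a morphism $Y \to Y'$ over $S$, which is an isomorphism on classical truncations and an equivalence over $X$, such that $Y'$ is homotopically finitely presented over $S$.
\end{thm}

\begin{proof}
Let $j : X \to Y$ be the inclusion, $Z \coloneqq Y \setminus X$ and $L \coloneqq L_{Y/S}$. We first approximate $L$ by a perfect complex, then create a long gap in the cotangent complex, and finally remove everything above the gap.

1.\ Let $E$ be a perfect complex with $j^* E \simeq j^* L$, and consider the adjoint morphism $E \to j_* j^* L$. We use the argument of Neeman \cite{Nee92}. By Proposition \ref{generate}, the category of complexes supported on $Z$ is compactly generated by its perfect objects. Hence, the composition $E \to \cofib(L \to j_* j^* L)$ factors through a perfect complex $Q$ supported on $Z$. With $M_0 \coloneqq \fib(E \to Q)$ we get a morphism $M_0 \to L$ which is an equivalence on $X$. Its cofiber is almost perfect and supported on $Z$.

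Let $a$ be the constant of Proposition \ref{intro-approx}. Choose $n \geq 2$ such that $M_0$ has Tor-amplitude $\leq n$ and
\[n > a + c(Y).\]
We apply Proposition \ref{intro-approx} to $\cofib(M_0 \to L)$ and attach the resulting complex to $M_0$. This gives a cofiber sequence
\[M \to L \xrightarrow{\;\eta\;} C,\]
where $M$ is perfect of Tor-amplitude $\leq n+a$, and $C$ is $n$-connective and supported on $Z$. By \eqref{vanish} and the choice of $n$,
\begin{equation}\label{split}
\Hom(M,F) = 0 \quad \text{for all $2n$-connective } F \in \D(Y).
\end{equation}

2.\ Let $N_k \coloneqq 2n+k-1$. We construct square-zero extensions $Y \to Y_1 \to Y_2 \to \cdots$ over $S$ and morphisms
\[\rho_k : L_{Y_k/S}|_Y \to M\]
with $N_k$-connective cofibers, all of which are equivalences over $X$. For $k=1$ we take $Y_1 \coloneqq Y^\eta$ and the morphism of Lemma \ref{error}.

Suppose that $u : Y \to Y_k$ and $\rho_k$ are given. By \eqref{split}, $\rho_k$ has a section. Hence,
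\[u^* L_{Y_k/S} \simeq M \oplus D,\]
where $D$ is $(N_k-1)$-connective and supported on $Z$. Let $\eta_k : L_{Y_k/S} \to u_* D$ be adjoint to the projection onto $D$. Since $u$ is affine, $u_* D$ is $(N_k-1)$-connective. We define $Y_{k+1} \coloneqq Y_k^{\eta_k}$, and we define $\rho_{k+1}$ as the composition
\[L_{Y_{k+1}/S}|_Y \to u^* \fib(\eta_k) = \fib(u^* L_{Y_k/S} \to u^* u_* D) \to \fib(u^* L_{Y_k/S} \to D) \simeq M.\]
The first morphism comes from Lemma \ref{error}, so that its cofiber is $(N_k+1)$-connective. The cofiber of the second one is $\fib(u^* u_* D \to D)$. This is $(N_k+1)$-connective by Remark \ref{mult}, because $\O_{Y_k} \to \O_Y$ has a $1$-connective fiber. Both morphisms are equivalences over $X$. Thus, $\rho_{k+1}$ has the required properties.

3.\ Let $Y' \coloneqq Y_\infty$ as in Remark \ref{tower}, and let $L' \coloneqq L_{Y'/S}|_Y$. Then $Y \to Y'$ is an isomorphism on classical truncations and an equivalence over $X$. For every $k$ the cofiber of the composition
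\[L' \to L_{Y_k/S}|_Y \xrightarrow{\;\rho_k\;} M\]
is $(N_k-1)$-connective. By (P1), $L'$ is almost perfect. Moreover, for every discrete module $F$ on an affine \'etale chart we have
\[\pi_i(L' \otimes F) \cong \pi_i(M \otimes F) = 0 \quad \text{for } n+a < i < N_k-2.\]
Since $k$ is arbitrary, $L'$ has Tor-amplitude $\leq n+a$. By (P4) and (P3), $L_{Y'/S}$ is perfect, and we conclude by (L1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-hfp}]
The complex $L_{X/S}$ is perfect. By Theorem \ref{intro-afp} it extends to a perfect complex on a compactification $Y$ which is almost of finite presentation. The space $Y'$ of Theorem \ref{perfectify} has the same classical truncation as $Y$ and contains $X$ as an open subspace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-lift}(2)]
If $Y$ is homotopically finitely presented, then $L_{Y/S}|_{Y_0}$ is a perfect extension of $L_{X/S}|_{X^{\cl}}$. Conversely, let $E_0$ be such an extension. Then $L_{X/S}$ is perfect by (P3). Apply Theorem \ref{lift} with $E=L_{X/S}$, and then Theorem \ref{perfectify}.
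\end{proof}

\begin{ex}\label{cone}
Let $k$ be a field of characteristic zero, let $V \subseteq \mathbb{A}^4_k$ be the cone $xy=zw$, and let $Y_0 \subseteq \mathbb{P}^4_k$ be its closure. The class group of $V$ is $\IZ$, and its Picard group is trivial. The function $x+y$ cuts out a prime divisor which contains the vertex. Hence, its complement $X_0 \subseteq V$ is smooth and affine and carries a non-trivial line bundle $N$. The derived scheme
\[X \coloneqq \Spec_{X_0} \Sym(N[1])\]
is homotopically finitely presented over $k$, and $L_{X/k}|_{X_0} \simeq \Omega^1_{X_0} \oplus N[1]$ has determinant $N^{-1}$. This complex does not extend to a perfect complex on $V$. Therefore $Y_0$ underlies a compactification of $X$ which is almost of finite presentation, but none which is homotopically finitely presented.
\end{ex}

\begin{rem}\label{limits}
The construction of $\rho_1$ uses the bound $2n$ in Lemma \ref{error}. For simplicial commutative rings outside of characteristic zero only the bound $n+2$ is available, which does not suffice for \eqref{split}. We do not know whether Theorem \ref{intro-hfp} holds in that case. Notice also that the Tor-amplitude of $L_{Y'/S}$ will usually be larger than that of $L_{X/S}$.
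\end{rem}

\section{The twisted inverse image}
\label{sec:dual}

In our homological grading, $\D^+(X)$ consists of the complexes $F$ with $\pi_i F = 0$ for $i \gg 0$. These are preserved by pushforwards and by flat pullbacks. For every morphism of spaces $p$, the functor $p_*$ preserves colimits and lowers connectivity by a bounded amount. Hence, it has a right adjoint $p^\times$, which also preserves $\D^+$.

The following base change theorem is well-known, see \cite[\S\S 4.4--4.6]{Lip09} and \cite[\S 6.4]{Lur18}. We recall the proof from \cite{Nee14}, since it shows where the finiteness of the compactification enters.

\begin{lemma}\label{basechange}
Let $p : Y \to S$ be proper and almost of finite presentation, and let $g : S' \to S$ be flat. Let $p' : Y' \to S'$ and $g' : Y' \to Y$ be the base changes. Then the canonical morphism $\beta : g'^* p^\times F \to p'^\times g^* F$ is an equivalence for all $F \in \D^+(S)$.
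\end{lemma}

\begin{proof}
Let $P$ be a perfect complex on $Y$. Then $M \coloneqq p_* P$ is almost perfect by the spectral version of Kiehl's theorem \cite[Theorem 5.6.0.2]{Lur18}. Let $\HOM$ denote the internal hom of quasi-coherent complexes. By base change and the projection formula, $p'_* \HOM(g'^* P,\beta)$ identifies with the canonical morphism
\[g^* \HOM(M,F) \to \HOM(g^* M,g^* F).\]
This morphism is an equivalence if $M$ is replaced by a perfect complex. If $M$ is replaced by an $n$-connective complex and $F$ is $k$-truncated, then both sides are $(k-n)$-truncated. By Proposition \ref{intro-approx} it is therefore an equivalence for $M$.

Now let $V \to S'$ be \'etale with $V$ affine. Then $V \to S$ is quasi-affine, and so is its base change $h : Y \times_S V \to Y$. We have shown that $h_*(\cofib(\beta)|_{Y \times_S V})$ is right orthogonal to all perfect complexes, so that it vanishes by Proposition \ref{generate}. Since $h_*$ is conservative and $V$ is arbitrary, $\cofib(\beta)=0$.
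\end{proof}

\begin{recol}
We use the following pasting theorem of Cnossen, Lenz and Linskens \cite[Theorem A]{CLL25}. Let $I,P \subseteq E$ be wide subcategories of an $\infty$-category $\mathcal{C}$ which are closed under base change. Assume that $I$ and $P$ are left cancellable, that the morphisms in $I \cap P$ are truncated, and that every morphism in $E$ has the form $p \circ j$ with $j \in I$ and $p \in P$. Then every $(I,P)$-biadjointable functor from $\mathcal{C}^{\mathrm{op}}$ to an $(\infty,2)$-category extends to the associated $(\infty,2)$-category of spans.

We apply this with values in $\infty$-categories, with both $1$-morphisms and $2$-morphisms reversed. A biadjointable functor is then a covariant functor $f \mapsto f_*$ on $\mathcal{C}$ such that $j_*$ has a left adjoint $j^*$ for $j \in I$, such that $p_*$ has a right adjoint $p^\times$ for $p \in P$, and such that the exchange morphisms
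\begin{equation}\label{exchange}
j^* f_* \to f'_* j'^*, \qquad f'_* p'^\times \to p^\times f_*, \qquad j'^* p^\times \to p'^\times j^*
\end{equation}
of the respective cartesian squares are equivalences. The extension restricts to a contravariant functor $e \mapsto e^!$ on $E$ with $j^! \simeq j^*$ and $p^! \simeq p^\times$.
\end{recol}

\begin{proof}[Proof of Theorem \ref{intro-dual}]
Let $\mathcal{C}$ be the $\infty$-category of spaces. Let $E$ consist of the separated morphisms almost of finite presentation, and let $I$ and $P$ consist of the \'etale and of the proper ones among them. These classes are closed under composition and base change, and they are left cancellable by (L1) and the classical cancellation properties. \'Etale morphisms are $0$-truncated. The factorizations exist by Theorem \ref{intro-afp}.

Consider the functor $X \mapsto \D^+(X)$, $f \mapsto f_*$. The first morphism in \eqref{exchange} is an equivalence by base change. The second one arises by passing to right adjoints in the base change equivalence $f^* p_* \simeq p'_* f'^*$ on unbounded complexes. The third one is an equivalence by Lemma \ref{basechange}. We obtain the functor $f \mapsto f^!$, with $f^! \simeq j^* p^\times$ for every factorization $f = p \circ j$. Such factorizations are stable under base change, so that Lemma \ref{basechange} also gives $g'^* f^! \simeq f'^! g^*$ for every flat morphism $g$.

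Finally, classical schemes form a full subcategory of $\mathcal{C}$, their separated pseudo-coherent morphisms belong to $E$, and flat base change agrees with classical base change. Passing to homotopy categories yields the last assertion.
\end{proof}

\end{document}
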